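# Conditional ergodicity and locality in large domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The general ergodic theory of nonlinear filters requires observations that are effectively finite-dimensional. It gives no control over a spatially extended system whose number of sensors grows with its volume, a regime in which conditioning can create phase transitions. We develop a method for this regime that needs neither ergodicity of the signal, nor weak interactions, nor accurate observations. Under an entropy condition, the filter of every observable function is stable in time and local in space, uniformly in the size of the system. Observability can be checked by computing Lie brackets. We verify these conditions for the two-dimensional stochastic Navier–Stokes equation with friction, at every viscosity, when a single velocity component is measured on an arbitrarily coarse lattice in arbitrarily strong noise. To any given accuracy, the optimal estimate of the flow is then determined by the data in a space-time box whose size does not depend on the domain. It follows that the filter is stable on the whole plane, and that a localized importance sampler needs a number of particles independent of the domain.

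## 1. Introduction

A Markov process that forgets its initial condition need not do so when it is conditioned on noisy observations. Deciding when it does has been a basic problem of filtering theory since the work of Kunita [13]. For Harris chains with nondegenerate observations it was settled by van Handel [20]. Tong and van Handel [19] extended this theory to infinite-dimensional signals, with a randomly forced fluid observed at finitely many points as their leading example.

In [19] the observations must remain effectively finite-dimensional, and the removal of this restriction is left open. The restriction matters in data assimilation, where the domain is many correlation lengths across and the number of sensors is proportional to its area. A useful theory must then be uniform in the size of the domain. There is also a real obstruction: Rebeschini and van Handel [16] showed that with infinitely many sensors, the filter of an i.i.d. signal can become unstable when the observation noise is small.

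We will show that no such transition occurs for a two-dimensional fluid. On the torus of side $L=N\ell$, consider a stationary solution of
$$du=\{\nu\Delta u-\gamma u-(u\cdot\nabla)u-\nabla\Pi\}\,dt+dw,\qquad \nabla\cdot u=0,$$
where the forcing $w$ is white in time and smooth and homogeneous in space. We observe
$$dY^z_t=Hu_t(\ell z)\,dt+dB^z_t,\qquad z\in(\mathbb Z/N\mathbb Z)^2,$$
for some nonzero matrix $H$. The viscosity $\nu>0$, the friction $\gamma>0$, the sensor spacing $\ell$ and the size of $H$ are arbitrary. Theorem 4.2 states that for every bounded continuous local function $f$,
$$\lim_{R,T\to\infty}\limsup_{N\to\infty}\Big\|\mathbf E\big[f(u_0)\,\big|\,(u_t)_{t\le -T},\ \text{all data up to time }0\big]-\mathbf E\big[f(u_0)\,\big|\,\text{data from }|z|_\infty\le R,\ t\in[-T,0]\big]\Big\|_2=0. \tag{1.1}$$
The filter thus forgets the initial state at a rate independent of the domain, and it also forgets distant sensors. The second property is the premise of the localization schemes used in large-scale data assimilation. We neither prove nor use any mixing property of the unconditioned flow that is uniform in $L$.

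To our knowledge, all earlier dimension-free results lie in more special regimes. The closest is in [16], where an entropy argument gives filter stability for translation-invariant spin systems in continuous time when *every* spin is observed. Other results assume weak coupling [3, 17], log-concavity [22], or complete and accurate observations [5]. Results based on synchronization [2, 18] need enough observations to resolve the unstable scales. In (1.1) the sensors may be far too sparse and noisy to track the flow, and the filter may remain very uncertain.

The proof starts, as in [16], from the fact that a finite amount of information per site cannot improve the prediction of the observations forever. This controls only the sensor readings. To reach the hidden coordinates we would like to differentiate the predictions repeatedly in time, but the simultaneous data from all the other sensors interfere with this. We get around the difficulty by revealing the data of a short time interval in a random spatial order and stopping at a small density. At that stage the next group of sensors says almost nothing about the initial state, while the data already revealed are too sparse to bias the local dynamics. Random revealing comes from the pinning method [15], which was used for static estimation on amenable graphs in [6].

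We obtain in this way every function generated from the sensors by multiplication and by the generator. This is the observable space of van Handel [21] (see also [11]), which can be explored with the brackets of the estimation algebra [10]. For the fluid these brackets act on Fourier modes much like those in [1, 9]. Point sensors alias infinitely many modes, and we separate them using the singularity of the pressure at zero wavenumber.

Section 2 introduces the setting and the notion of observability. Section 3 proves the general locality theorem, and Section 4 applies it to the Navier–Stokes equation. Our results have three limitations. They are qualitative, in that no rate in $R$ or $T$ is obtained. They concern the stationary regime, as in [16]. Finally, the observations are in continuous time, which the proof uses in an essential way.

## 2. Observability

This section identifies the functions of the signal that can be estimated from a few sensors over a short time.

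### 2.1. Setting and notation

We consider a sequence of models indexed by $N$, and usually suppress $N$. Let $\mathbb G=(\mathbb Z/N\mathbb Z)^d$. The signal $(X_t)_{t\in\mathbb R}$ is a stationary Markov process with continuous paths in a Polish space $E_N$. The group $\mathbb G$ acts on $E_N$ and preserves the law of $X$.

To compare different sizes, we fix a real commutative algebra $\mathscr P\ni1$ with an action $f\mapsto f_z$ of $\mathbb Z^d$. Its elements define measurable functions on every $E_N$, compatibly with the algebra operations and with translations. Given a vector $h$ with finitely many components in $\mathscr P$, the observations are
$$dY^z_t=h_z(X_t)\,dt+dB^z_t,\qquad z\in\mathbb G,$$
where the $B^z$ are independent standard Brownian motions, independent of $X$.

We write $Y^A_{s,t}=(Y^z_r-Y^z_s)_{z\in A,\,r\in[s,t]}$ and omit $A$ when $A=\mathbb G$. The $\sigma$-fields generated by $X$ and by the increments of $Y$ on $[s,t]$ are $\mathcal F^X_{s,t}$ and $\mathcal F^Y_{s,t}$. The time shift is $\Theta^t$. We set
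$$\|\xi\|_p^*=\limsup_{N\to\infty}\|\xi\|_p,$$
where $\|\cdot\|_p$ is the $L^p(\mathbf P)$ norm. Norms of functions on $E_N$ refer to their value at $X_0$. A subset of $\mathscr P$ is called *closed* if it contains every $f\in\mathscr P$ that it approximates in all the seminorms $\|\cdot\|_p^*$, $p<\infty$.

**Assumption 2.1 (Local dynamics).** There is a linear map $\mathscr L:\mathscr P\to\mathscr P$ such that the following hold for all $f,g\in\mathscr P$ and $p<\infty$.

(a) $\|f\|_p^*<\infty$.

(b) There are functions $\mathscr L_Nf$ with $\|\mathscr L_Nf-\mathscr Lf\|_p^*=0$ such that $M^f_t=f(X_t)-f(X_0)-\int_0^t\mathscr L_Nf(X_s)\,ds$ is a continuous martingale.

(c) $d\langle M^f,M^g\rangle_t=\Gamma_N(f,g)(X_t)\,dt$, where $\limsup_N\sum_{z\in\mathbb G}\|\Gamma_N(f,f_z)\|_p<\infty$.

This assumption is in force throughout Sections 2 and 3. By the Burkholder–Davis–Gundy inequality, for all large $N$,
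$$\|f(X_t)-f(X_0)\|_p\le C_{f,p}\sqrt t,\qquad 0\le t\le1. \tag{2.1}$$

### 2.2. The observable space

A *martingale term* on $[0,\delta]$ is a finite sum
$$M=\sum_j\Xi_j\,\big(M^{g_j}_{s_j'}-M^{g_j}_{s_j}\big).$$
Here $g_j\in\mathscr P$ and $0\le s_j<s_j'\le\delta$ do not depend on $N$, and $\Xi_j$ is $\mathcal F^X_{0,s_j}$-measurable with $\|\Xi_j\|_p^*<\infty$ for all $p$.

**Definition 2.2 (Observability).** A function $f\in\mathscr P$ is *observable* if for all $p<\infty$ and $\varepsilon,\delta>0$ there exist

- a polynomial $G$, not depending on $N$, in finitely many increments of $Y$ over subintervals of $[0,\delta]$, and
- a martingale term $M$ on $[0,\delta]$,

such that $\|\mathbf E[G|X]-f(X_0)-M\|_p^*\le\varepsilon$. The set of observable functions is denoted $\mathscr O$.

The estimator $G$ must be nearly unbiased, but its variance may be very large.

**Lemma 2.3.** *$\mathscr O$ is a closed translation-invariant linear space that contains $1$. It is preserved by $\mathscr L$ and by multiplication by the components of $h_z$.*

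*Proof.* The first sentence is immediate. Let $f\in\mathscr O$ and $0<\eta<\min(1,\delta/2)$. Choose $G,M$ for $f$ on $[0,\delta/2]$, with exponent $2p$ and accuracy $\eta^2$. To lighten notation, let $h$ be scalar and set $\bar h=\eta^{-1}\int_0^\eta h_z(X_s)\,ds$. Increments of $Y$ on disjoint intervals are independent given $X$, so (2.1) gives
$$\mathbf E[\eta^{-1}(Y^z_\eta-Y^z_0)\,G\circ\Theta^\eta\,|\,X]=(h_zf)(X_0)+\bar h\,M\circ\Theta^\eta+O(\sqrt\eta).$$
By Assumption 2.1(b), and (2.1) applied to $\mathscr Lf$,
$$\mathbf E[\eta^{-1}(G\circ\Theta^\eta-G)\,|\,X]=\mathscr Lf(X_0)+\eta^{-1}(M^f_\eta+M\circ\Theta^\eta-M)+O(\sqrt\eta).$$
The errors are measured in $\|\cdot\|_p^*$, with constants depending only on $f,h,p$. In each identity the middle term is a martingale term on $[0,\delta]$. Now take $\eta$ small. ∎

The space $\mathscr O$ need not be an algebra, so it is convenient to work with its multipliers,
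$$\mathscr V=\{g\in\mathscr P:g\mathscr O\subseteq\mathscr O\}.$$

**Corollary 2.4 (Bracket criterion).** *$\mathscr V$ is a closed translation-invariant algebra contained in $\mathscr O$, and it contains the components of $h$. If $g,g'\in\mathscr V$ and the commutator $[[\mathscr L,g],[\mathscr L,g']]$ is multiplication by an element of $\mathscr P$, then this element belongs to $\mathscr V$.*

*Proof.* Closedness follows from Hölder's inequality, and $\mathscr V\subseteq\mathscr O$ because $1\in\mathscr O$. The operators that preserve $\mathscr O$ form an algebra containing $\mathscr L,g,g'$. The remaining claims follow from Lemma 2.3. ∎

## 3. Locality of the filter

We now show that the filter of an observable function is stable and local, provided that the model satisfies an entropy condition.

### 3.1. The main result

For a process $\xi$ started at zero, let $\mathsf H(\xi|\mathcal G)$ be the expected relative entropy of $\mathbf P[\xi\in\cdot\,|\mathcal G]$ with respect to Wiener measure. We write $\mathsf H(\xi)$ when $\mathcal G$ is trivial. Wiener measure is a product over sites and over time intervals. Thus $\mathsf H$ is superadditive over disjoint sets of sites, and obeys the chain rule in time.

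Let $\Lambda=\{0,\ldots,R-1\}^d$ and define
$$e(R,T)=\limsup_{N\to\infty}\big\{N^{-d}\,\mathsf H(Y_{0,T}|X_0)-R^{-d}\,\mathsf H(Y^\Lambda_{0,T})\big\}\ge0.$$
Both terms are at most $\frac12T\|h\|_2^2$. Their difference is the cost per site, in relative entropy, of ignoring $X_0$ and treating the data in different boxes of side $R$ as independent.

**Assumption 3.1 (Sublinear information).** $\displaystyle\lim_{T\to\infty}\limsup_{R\to\infty}e(R,T)/T=0$.

We compare the two $\sigma$-fields
$$\mathcal F^+_T=\mathcal F^X_{-\infty,-T}\vee\mathcal F^Y_{-\infty,0},\qquad \mathcal F^-_{R,T}=\sigma\{Y^z_{-T,0}:|z|_\infty\le R\}.$$
Given a function $f$ on each $E_N$ with $\|f\|_2^*<\infty$, we say that *the filter is local at $f$* if
$$\lim_{R,T\to\infty}\big\|\mathbf E[f(X_0)|\mathcal F^+_T]-\mathbf E[f(X_0)|\mathcal F^-_{R,T}]\big\|_2^*=0. \tag{3.1}$$
The norm in (3.1) is nonincreasing in $R$ and $T$. The functions at which the filter is local form a linear space that is closed under $\|\cdot\|_2^*$-limits. Any two $\sigma$-fields between $\mathcal F^-_{R,T}$ and $\mathcal F^+_T$ also give nearly the same estimate. In particular, (3.1) contains filter stability uniformly in the size:
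$$\big\|\mathbf E[f(X_T)|X_0,Y_{0,T}]-\mathbf E[f(X_T)|Y_{0,T}]\big\|_2^*\xrightarrow{T\to\infty}0.$$

**Theorem 3.2 (Observability implies locality).** *Under Assumptions 2.1 and 3.1, the filter is local at every $f\in\mathscr O$.*

### 3.2. Revealing a sparse set of sensors

The proof rests on two lemmas. The first finds a time and a sparse set of sensors, given which the next local observations say little about the remote information. For $A\subseteq\Lambda$ and $t,\delta\geq 0$, put
$$\mathcal H=\sigma\{Y^\Lambda_{0,t},Y^A_{t,t+\delta}\}\subseteq\mathcal H^+=\sigma\{X_0,Y_{0,t},Y^A_{t,t+\delta}\}.$$
Conditional mutual information is denoted $I(\,\cdot\,;\cdot\,|\,\cdot\,)$.

**Lemma 3.3.** *Let $0\in B\subset\mathbb Z^d$ be finite, $\delta^{-1}\in\mathbb N$ and $0<\rho<1$. There exist $R,T$ such that the following holds for all large $N$, with $Z=\{z:z+B\subseteq\Lambda\}$. For some $t\in[0,T-\delta]$ and some $A\subseteq\Lambda$ with $|A|\le\rho|B||Z|$,*
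$$\frac1{|Z|}\sum_{z\in Z}I(\mathcal H^+;Y^{z+B}_{t,t+\delta}\,|\,\mathcal H)\le2\rho.$$

*Proof.* Choose integers $R,T$ with $|Z|\ge|\Lambda|/2$ and $e(R,T)<\rho^2T$. Let $\mathcal K_t=\sigma\{X_0,Y_{0,t}\}$ and $\mathcal C_t=\sigma\{Y^\Lambda_{0,t}\}$. Define
$$\iota(t)=I(\mathcal K_t;Y^\Lambda_{t,t+\delta}|\mathcal C_t)=\mathsf H(Y^\Lambda_{t,t+\delta}|\mathcal K_t)-\mathsf H(Y^\Lambda_{t,t+\delta}|\mathcal C_t).$$
The torus contains $\lfloor N/R\rfloor^d$ disjoint translates of $\Lambda$, and $\mathcal K_t$ is translation invariant. By superadditivity, the first term on the right is at most $\lfloor N/R\rfloor^{-d}\,\mathsf H(Y_{t,t+\delta}|\mathcal K_t)$. Summing over $t=0,\delta,\ldots,T-\delta$ with the chain rule, we get for large $N$
$$\sum_t\iota(t)\le\lfloor N/R\rfloor^{-d}\,\mathsf H(Y_{0,T}|X_0)-\mathsf H(Y^\Lambda_{0,T})\le\rho^2T|\Lambda|.$$
Hence $\iota(t)\le\rho^2|\Lambda|$ for some $t$.

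Let $z_1,z_2,\ldots$ be independent and uniform in $Z$. Put $A_j=\bigcup_{i\le j}(z_i+B)$ and $m=\lceil\rho|Z|\rceil$. For every realization of these points, the chain rule gives
$$\sum_{j=0}^{m-1}I\big(\mathcal K_t;Y^{z_{j+1}+B}_{t,t+\delta}\,\big|\,\mathcal C_t,Y^{A_j}_{t,t+\delta}\big)=I\big(\mathcal K_t;Y^{A_m}_{t,t+\delta}\,\big|\,\mathcal C_t\big)\le\iota(t).$$
So for some $j<m$ and some realization $A$ of $A_j$, the average of the $j$th term over $z_{j+1}$ is at most $\rho^2|\Lambda|/m\le2\rho$. Finally, $|A|\le(m-1)|B|\le\rho|B||Z|$. ∎

The second lemma shows that future data from a sparse set leave most local martingales nearly unbiased. It requires no bound on the speed at which influence propagates, which is important for an incompressible fluid.

**Lemma 3.4.** *Let $g\in\mathscr P$, $t\ge 0$, $0\le s<s'\le\delta\le1$ and $A,Z\subseteq\mathbb G$. Set*
$$m_z=M^{g_z}_{t+s'}-M^{g_z}_{t+s},\qquad \mathcal G=\mathcal F^X_{-\infty,t+s}\vee\sigma\{Y_{0,t},Y^A_{t,t+\delta}\}.$$
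*For all large $N$, with $C$ depending only on $g$ and $h$,*
$$\sum_{z\in Z}\|\mathbf E[m_z|\mathcal G]\|_1\le C\sqrt{|A||Z|}.$$

*Proof.* Let $\mathbf Q$ be the law of $(X,Y_{0,t},Y^A_{t,t+\delta})$ under which the last variable is replaced by an independent Brownian motion. Then
$$\mathrm{KL}(\mathbf P\|\mathbf Q)=\tfrac12\delta|A|\,\|h\|_2^2.$$
Write the $\mathcal G$-measurable signs $\epsilon_z=\operatorname{sign}\mathbf E[m_z|\mathcal G]$ as functions of the variables that generate $\mathcal G$. Under $\mathbf Q$, the sum $S=\sum_{z\in Z}\epsilon_zm_z$ is an increment of a continuous local martingale. Its bracket is at most
$$V=\sum_{z,w\in Z}\int_{t+s}^{t+s'}|\Gamma_N(g_z,g_w)(X_r)|\,dr.$$
Therefore $\mathbf E_{\mathbf Q}\exp(\theta S-\theta^2V/2)\le1$ for every $\theta>0$. The variational formula for relative entropy gives
$$\theta\,\mathbf ES\le\tfrac12\theta^2\,\mathbf EV+\mathrm{KL}(\mathbf P\|\mathbf Q).$$
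Now $\mathbf ES$ is the sum to be estimated, and $\mathbf EV\le C|Z|$ by Assumption 2.1(c). It remains to optimize over $\theta$. ∎

*Proof of Theorem 3.2.* Fix $f\in\mathscr O$, $\varepsilon>0$ and $\delta^{-1}\in\mathbb N$. Take $G,M$ as in Definition 2.2 with $p=1$. Let $B\ni0$ be a finite set containing the sites used by $G$. Given $\rho$, take $R,T,t,A,Z$ from Lemma 3.3. Below, $N$ is large, and $C$ may depend on $f,G,M$ but not on $\rho,R,T,N$.

Let $G_z,M_z$ be the translates of $G,M$ by $z$ in space and by $t$ in time. Write
$$\Delta\xi=\mathbf E[\xi|\mathcal H^+]-\mathbf E[\xi|\mathcal H].$$
Truncating $G_z$ at level $K$ and applying Pinsker's inequality gives
$$\|\Delta G_z\|_1\le K\sqrt{2I(\mathcal H^+;Y^{z+B}_{t,t+\delta}|\mathcal H)}+2\|G\|_2^2/K.$$
With $K=\rho^{-1/4}$, the average of $\|\Delta G_z\|_1$ over $Z$ is at most $C\rho^{1/4}$.

Next consider one summand $\Xi_zm_z$ of $M_z$, with $\mathcal G$ as in Lemma 3.4. As $\mathcal H^+\subseteq\mathcal G$ and $\Xi_z$ is $\mathcal G$-measurable,
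$$\|\Delta(\Xi_zm_z)\|_1\le2\|\Xi_z\|_2\,\|\mathbf E[m_z|\mathcal G]\|_2\le C\,\|\mathbf E[m_z|\mathcal G]\|_1^{1/3}\,\|m_z\|_4^{2/3}.$$
By Lemma 3.4, the average of $\|\Delta M_z\|_1$ over $Z$ is at most $C\rho^{1/6}$.

All but a fraction $\rho|B|^2$ of the points $z\in Z$ satisfy $(z+B)\cap A=\varnothing$. For these $z$, the variable $G_z$ is independent of $\mathcal H^+$ given $X$, so $\Delta G_z=\Delta\mathbf E[G_z|X]$. Since $\|\mathbf E[G_z|X]-f_z(X_t)-M_z\|_1\le2\varepsilon$, we conclude that some $z\in Z$ satisfies
$$\|\Delta f_z(X_t)\|_1\le4\varepsilon+C\rho^{1/6}.$$
Interpolation with the fourth moment yields
$$\|\Delta f_z(X_t)\|_2^2\le C_f(4\varepsilon+C\rho^{1/6})^{2/3}, \tag{3.2}$$
where $C_f$ depends only on $f$.

It remains to remove the auxiliary $\sigma$-fields. By $t\le T$, stationarity and the Markov property,
$$\|\mathbf E[f(X_0)|\mathcal F^+_T]\|_2\le\|\mathbf E[f(X_0)|\mathcal F^+_t]\|_2=\|\mathbf E[f_z(X_t)|X_0,Y_{0,t}]\|_2\le\|\mathbf E[f_z(X_t)|\mathcal H^+]\|_2.$$
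On the other hand, $\mathcal H\subseteq\sigma\{Y^\Lambda_{0,t+\delta}\}$, while $t+\delta\le T$ and $\Lambda\subseteq z+[-R,R]^d$. Thus (2.1) gives
$$\|\mathbf E[f_z(X_t)|\mathcal H]\|_2\le\|\mathbf E[f_z(X_{t+\delta})|\mathcal H]\|_2+C_f\sqrt\delta\le\|\mathbf E[f(X_0)|\mathcal F^-_{R,T}]\|_2+C_f\sqrt\delta.$$
Combining these bounds with (3.2) and Pythagoras' theorem, the square of the norm in (3.1) is at most
$$C_f\big\{(4\varepsilon+C\rho^{1/6})^{2/3}+\sqrt\delta\big\}.$$
Take $\varepsilon,\delta$ small and then $\rho$ small. Monotonicity in $R$ and $T$ completes the proof. ∎

### 3.3. Particle approximation

Locality bounds the number of samples needed to compute the filter. Let $X^1,\ldots,X^n$ be independent copies of $X$, independent of $(X,Y)$. Give them the local likelihood weights
$$w_i=\exp\sum_{|z|_\infty\le R}\Big\{\int_{-T}^0h_z(X^i_t)\cdot dY^z_t-\frac12\int_{-T}^0|h_z(X^i_t)|^2\,dt\Big\}.$$

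**Corollary 3.5.** *Suppose that $|f|\le1$ and that the filter is local at $f$. For every $\varepsilon>0$ there are $R,T,n$, not depending on $N$, such that*
$$\Big\|\frac{\sum_{i\le n}w_if(X^i_0)}{\sum_{i\le n}w_i}-\mathbf E[f(X_0)|\mathcal F^Y_{-\infty,0}]\Big\|_1^*\le\varepsilon.$$

*Proof.* By (3.1) we may replace $\mathcal F^Y_{-\infty,0}$ by $\mathcal F^-_{R,T}$. We then use a truncation argument as in [4]. Let $w$ be the density of the posterior given $\mathcal F^-_{R,T}$ with respect to the prior. The weights are proportional to $w(X^i)$, and
$$\mathbf E\int w\log w\le I_0:=\tfrac12(2R+1)^dT\|h\|_2^2.$$
Hence $\mathbf E\int w\mathbf 1_{w>K}\le(I_0+1)/\log K$ for $K>1$. For any $|g|\le1$, the empirical mean of $wg$ therefore has $L^1$ error at most $\sqrt{K/n}+2(I_0+1)/\log K$. The error of the ratio is at most the sum of these errors for $g=f$ and $g=1$. Choose $K$ large and then $n$ large. ∎

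## 4. The stochastic Navier–Stokes equation

We now verify the assumptions of the general theory for the model of the introduction.

### 4.1. Model and results

Let $\mathbb T=\mathbb R^2/L\mathbb Z^2$ with $L=N\ell$. Let $E_N$ be the space of smooth divergence-free fields on $\mathbb T$ with mean zero, which we view as periodic fields on $\mathbb R^2$. Translation by $z$ is $u\mapsto u(\cdot+\ell z)$, and $h(u)=Hu(0)$. The signal solves
$$du=F(u)\,dt+\nabla^\perp q(D)\,dW,\qquad F(u)=\nu\Delta u-\gamma u-\mathbb P\nabla\cdot(u\otimes u). \tag{4.1}$$
Here $W$ is a cylindrical Wiener process on $L^2(\mathbb T)$, $q(D)$ is the Fourier multiplier with symbol $q$, and $\mathbb P$ is the Leray projection. We use the conventions $k^\perp=(-k_2,k_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\operatorname{curl}u$.

**Assumption 4.1.** We have $\nu,\gamma,\ell>0$ and $H\ne0$. The symbol $q$ is an even Schwartz function with $q(k)\ge ce^{-C|k|}$ for some $c,C>0$.

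For each $L$, equation (4.1) defines a Markov process with a stationary law that is invariant under all spatial translations. Under this law the solution is continuous in every Sobolev space and all its Sobolev norms have finite moments [12, Chapter 2]; friction only improves the estimates given there. We fix such a law and write $X_t=u_t$.

**Theorem 4.2 (Locality for Navier–Stokes).** *Under Assumption 4.1, the filter is local at every bounded continuous function $f$ on $C(\mathbb R^2;\mathbb R^2)$, the latter having the locally uniform topology. That is, (1.1) holds. In particular, Corollary 3.5 applies.*

Because the estimate is local, it passes to infinite volume.

**Corollary 4.3 (Filter stability on the plane).** *The laws of $u$ on $C(\mathbb R\times\mathbb R^2;\mathbb R^2)$ are tight as $N\to\infty$. Let $\mathbf P_\infty$ be any limit point, observed by the sensors at all $z\in\mathbb Z^2$. For every bounded measurable $f$,*
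$$\mathbf E_\infty[f(u_0)|\mathcal F^+_T]-\mathbf E_\infty[f(u_0)|\mathcal F^-_{R,T}]\xrightarrow{R,T\to\infty}0\quad\text{in }L^2.$$
*In particular, $\mathbf E_\infty[f(u_T)|u_0,Y_{0,T}]-\mathbf E_\infty[f(u_T)|Y_{0,T}]\to0$ in $L^2$.*

The proofs occupy the rest of the paper. Constants never depend on $L$, which we take to be large. We fix a smooth radial cutoff $0\le\chi\le1$ that equals one on the unit disc and vanishes outside the disc of radius two. We will often use that a symbol in $H^2(\mathbb R^2)$ has an integrable kernel, with $L^1$ norm bounded by a constant times the $H^2$ norm.

### 4.2. Moment bounds

The vorticity is easy to control, but it does not bound the velocity uniformly in $L$. Following the idea of Zelik [23] for the deterministic equation, we use a local energy balance on a scale that depends on the size of the solution.

**Lemma 4.4.** *For $p\ge2$, every multi-index $\alpha$, and $0<\lambda<1$,*
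$$\|\omega(0)\|_p\le C\sqrt p,\qquad \|u(0)\|_p\le Cp^{2/3},\qquad \|\partial^\alpha u(0)\|_p\le C_{\alpha,p},\qquad \|\chi(D/\lambda)u(0)\|_2\le C\lambda.$$

*Proof.* *Vorticity.* Apply Itô's formula to $\int_{\mathbb T}\omega^p$ for even $p$. The transport term vanishes and the viscous term is nonpositive. Stationarity and homogeneity give $\gamma\,\mathbf E\,\omega(0)^p\le Cp\,\mathbf E\,\omega(0)^{p-2}$, which proves the first bound.

*Velocity.* Write $U_p=\|u(0)\|_p$. The Biot–Savart law on $\mathbb T$ gives the preliminary bound $U_p\le CL\sqrt p$.

Fix a nonnegative $\theta\in C_c^\infty(\mathbb R^2)$ that is positive on the closed unit disc and satisfies $\sum_{n\in\mathbb Z^2}\theta(\cdot+n)=1$. For $2\le\varrho\le L$, set $\theta_\varrho=\varrho^{-2}\theta(\cdot/\varrho)$ and $\mathsf e=\int_{\mathbb R^2}\theta_\varrho|u|^2$. By Itô's formula, the drift of $\mathsf e$ is at most $-2\gamma\mathsf e+C+\Phi$, where
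$$\Phi=\nu\int|u|^2\Delta\theta_\varrho+\int(|u|^2+2\Pi)\,u\cdot\nabla\theta_\varrho$$
and $\Pi$ is the pressure. The quadratic variation of $\mathsf e$ has density at most $C\varrho^{-2}\mathsf e$, since $|k|q(k)$ is bounded. Stationarity of $\mathsf e^p$ and Hölder's inequality therefore yield
$$2\gamma\|\mathsf e\|_p\le C(1+p\varrho^{-2})+\|\Phi\|_p. \tag{4.2}$$

If $\varrho=L$, the periodization of $\theta_\varrho$ is constant and $\Phi=0$. To estimate $\Phi$ in general, let $\operatorname{supp}\theta_\varrho$ lie in the disc $B_{b\varrho}$. Adding a constant to $\Pi$ does not change $\Phi$. Modulo a constant, $\Pi$ on this disc is the sum of a Calderón–Zygmund transform of $\mathbf 1_{B_{2b\varrho}}u\otimes u$ and a remainder bounded by
$$C\varrho\int_{|y|>2b\varrho}|y|^{-3}|u(y)|^2\,dy.$$
We use the $L^{3/2}$ boundedness of the transform, cover the plane by discs of radius $\varrho$, and apply homogeneity. If $\mathsf c$ is the mean of $|u|^3$ over $B_\varrho$, this gives
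$$\|\Phi\|_p\le C\varrho^{-2}\|\mathsf e\|_p+C\varrho^{-1}\|\mathsf c\|_p.$$
Moreover, Hölder's inequality applied to $|u|^3=(|u|^2)^{7/8}(|u|^{10})^{1/8}$ gives
$$\|\mathsf c\|_p\le C\|\mathsf e\|_p^{7/8}\,U_{10p}^{5/4}.$$
Choose $\varrho=\min\{L,\varrho_0+U_{10p}^{5/4}\}$ with $\varrho_0$ a large constant. In both cases (4.2) implies $\|\mathsf e\|_p\le C(1+p\varrho^{-2})$.

For $r\le\varrho$, the difference between $u(0)$ and the mean of $u$ over $B_r$ is the integral of $\omega$ against a kernel of $L^1$ norm at most $r$. The mean itself is at most $C(\varrho/r)\sqrt{\mathsf e}$. Hence
$$U_{2p}\le C\{r\sqrt p+(\varrho+\sqrt p)/r\}.$$
Taking $r^2=1+\varrho/\sqrt p$, we obtain
$$U_{2p}\le C\big(p^{1/2}+p^{1/4}U_{10p}^{5/8}\big).$$
The number $V=\sup_{p\ge2}p^{-2/3}U_p$ is finite by the preliminary bound. As $\frac14+\frac23\cdot\frac58=\frac23$, it satisfies $V\le C(1+V^{5/8})$. Thus $V\le C$.

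*Derivatives and low frequencies.* The stationary solution satisfies
$$u_0=-\int_0^\infty e^{t(\nu\Delta-\gamma)}\,\mathbb P\nabla\cdot(u_{-t}\otimes u_{-t})\,dt+\mathsf Z, \tag{4.3}$$
where $\mathsf Z$ is Gaussian and each of its derivatives has bounded variance. Let $|u|_{r,p}$ be the $C^r$ norm of the map $x\mapsto u(x)\in L^p(\mathbf P)$, for $r=0,\frac12,1,\ldots$.

The kernel of $e^{t\nu\Delta}\mathbb P\nabla\cdot$ has the form $t^{-3/2}K(x/\sqrt t)$, with $|\partial^\alpha K(x)|\le C_\alpha(1+|x|)^{-3-|\alpha|}$. It therefore maps $C^r$ to $C^{r+1/2}$ with norm at most $C(t^{-1/2}+t^{-3/4})$. So (4.3) gives
$$|u|_{r+1/2,p}\le C_{r,p}(1+|u|_{r,2p}^2),$$
and the third bound follows by induction. The last bound follows from (4.3) and Plancherel's theorem, since both terms carry a factor $|k|\le2\lambda$. ∎

### 4.3. Observability

Let $\mathcal U$ be the space of divergence-free fields on $\mathbb R^2$ all of whose derivatives are bounded. Let $\mathscr P$ be the algebra of functions on $\mathcal U$ spanned by the constants and by
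$$f(u)=\int\prod_{j=1}^n\partial^{\alpha_j}u_{i_j}(x_j)\,\mu(dx_1,\ldots,dx_n),$$
where $\mu$ is a finite signed measure.

A dyadic decomposition shows that $(1-\Delta)^{-1}\mathbb P\nabla\cdot$ has an integrable kernel. So $F$ extends to a map $\mathcal U\to\mathcal U$, and $u\mapsto\partial^\alpha F(u)(x)$ has components in $\mathscr P$. Set $e_k=\nabla^\perp e^{ik\cdot x}$ and $s=q^2$, and define
$$\mathscr Lf(u)=f'(u)[F(u)]+\frac12\int s(k)\,f''(u)[e_k,e_{-k}]\,\frac{dk}{(2\pi)^2}.$$

**Lemma 4.5.** *Assumption 2.1 holds.*

*Proof.* Part (a) follows from Lemma 4.4. The second-order term of $\mathscr L$ contracts $f''$ with the Schwartz kernel
$$Q(x)=(2\pi)^{-2}\int s(k)\,k^\perp\otimes k^\perp e^{ik\cdot x}\,dk,$$
so $\mathscr L$ preserves $\mathscr P$. By Itô's formula and Poisson summation, $\mathscr L_N$ is obtained by replacing $Q$ with $Q_L=\sum_nQ(\cdot+Ln)$. All derivatives of $Q_L$ converge boundedly and pointwise to those of $Q$, which gives (b) by dominated convergence. Finally, $\Gamma_N(f,f_z)$ contracts $f'$ and $f_z'$ with $Q_L$. Thus (c) follows from $\sup_x\sum_{z\in\mathbb Z^2}|\partial^\alpha Q(x-\ell z)|<\infty$. ∎

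The *symbol* of a linear functional $g\in\mathscr P$ is $k\mapsto g(e_k)$. It determines $g$ on every $E_N$. Let $\mathcal V$ be the complex span of the symbols of the linear functionals in $\mathscr V$. A nonzero row of $H$ shows that $\mathcal V$ contains $k\mapsto\xi\cdot k$ for some $\xi\in\mathbb R^2\setminus\{0\}$. Write $\mathbb K=(2\pi/\ell)\mathbb Z^2$ for the dual lattice.

**Lemma 4.6.** *The space $\mathcal V$ has the following properties.*

(i) *It is preserved by multiplication by smooth $\mathbb K$-periodic functions.*

(ii) *Suppose that $\phi_j\in\mathcal V$ vanish on a common neighborhood of $0$. If, for some $n$, they converge to $\phi$ in the norm $\max_{|\alpha|\le2}\sup_k(1+|k|)^{-n}|\partial^\alpha\phi(k)|$, then $\phi\in\mathcal V$.*

(iii) *If $\phi,\psi\in\mathcal V$, then $\mathcal V$ contains*
$$\{\phi,\psi\}(m)=\int c(a,m-a)\,\phi(a)\,\psi(m-a)\,da,$$
*where*
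$$c(a,b)=(a^\perp\cdot b)\Big[s(a)\frac{|a+b|^2-|a|^2}{|b|^2}+s(b)\frac{|a+b|^2-|b|^2}{|a|^2}\Big].$$

*Proof.* Translation multiplies a symbol by $e^{i\ell z\cdot k}$. Thus (i) follows by summing a Fourier series, as $\mathscr V$ is closed.

For (ii), the function $\phi/\{|k|^2(1+|k|^2)^{n+1}\}$ lies in $H^2$. So $\phi$ is the symbol of an integrable kernel applied to $(1-\Delta)^{n+1}\omega$. The kernels associated with $\phi_j$ converge in $L^1$, and Lemma 4.4 gives convergence in every $\|\cdot\|_p^*$.

For (iii), let $g,g'$ be linear with symbols $\phi,\psi$. Then $[\mathscr L,g]=\partial_v+g(F(u))$, where $\partial_v$ is the derivative in the constant direction
$$v=(2\pi)^{-2}\int s(k)\,\phi(-k)\,e_k\,dk.$$
With $v'$ defined similarly from $\psi$, the double commutator in Corollary 2.4 is multiplication by
$$\partial_v\,g'(F(u))-\partial_{v'}\,g(F(u)).$$
The contributions of $\nu\Delta-\gamma$ cancel, because its symbol and $s$ are even. What remains is linear in $u$. The vorticity equation gives
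$$-\mathbb P\nabla\cdot(e_k\otimes e_m+e_m\otimes e_k)=\beta(k,m)\,e_{k+m},\qquad \beta(k,m)=\frac{(k^\perp\cdot m)(|m|^2-|k|^2)}{|k+m|^2}.$$
The symbol of the commutator at $m$ is therefore, with $b=m-a$,
$$(2\pi)^{-2}\int\{s(a)\beta(-a,m)-s(b)\beta(-b,m)\}\,\phi(a)\,\psi(b)\,da=-(2\pi)^{-2}\{\phi,\psi\}(m).\qquad∎$$

**Proposition 4.7 (Saturation).** $C_c^\infty(\mathbb R^2\setminus\{0\})\subseteq\mathcal V$.

*Proof.* We identify $\mathbb R^2$ with $\mathbb C$ and define $\zeta(k)=s(k)(k_1+ik_2)^2$. Call $\psi$ *regular* if it is smooth, all its derivatives grow at most polynomially, and it vanishes within some fixed distance of $\mathbb K$.

*Step 1: if $\psi\in\mathcal V$ is regular, then $\zeta\psi,\bar\zeta\psi\in\mathcal V$.* Let $\eta(y)=\eta_0(|y|)(y/|y|)^3$, where $\eta_0\ge0$ is smooth, nonzero and supported in $(\frac12,1)$. This function integrates to zero against affine functions. By Lemma 4.6(i),
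$$\phi_\varepsilon(a)=(\xi\cdot a)\,\varepsilon^{-3}\sum_{n\in\mathbb K}\eta\big((a-n)/\varepsilon\big)\in\mathcal V.$$
With $\Psi(a,m)=(\xi\cdot a)\,c(a,m-a)\,\psi(m-a)$, we have
$$\{\phi_\varepsilon,\psi\}(m)=\sum_{n\in\mathbb K}\varepsilon^{-1}\int\eta(y)\,\Psi(n+\varepsilon y,m)\,dy.$$
For small $\varepsilon$, these symbols vanish on a common neighborhood of $0$.

For $a$ near $\mathbb K\setminus\{0\}$, the function $\Psi$ is smooth, because $\psi$ vanishes near $0$. As $s$ is Schwartz, the derivatives of $\Psi$ of order at most four are bounded by
$$C(1+|m|)^{C}\{(1+|a|)^{-3}+(1+|m-a|)^{-3}\}.$$
By Taylor's formula, the terms with $n\ne0$ sum to $O(\varepsilon)$ in a norm of the kind in Lemma 4.6(ii).

For $a$ near $0$, write $b=m-a$. The function $\Psi$ is the sum of a smooth part, which again contributes $O(\varepsilon)$, and the singular part
$$2(\xi\cdot a)\frac{(a^\perp\cdot b)(a\cdot b)}{|a|^2}\,s(b)\,\psi(b).$$
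Consequently $\{\phi_\varepsilon,\psi\}$ converges in the same norm to
$$2s(m)\psi(m)\int\eta(y)\frac{(\xi\cdot y)(y^\perp\cdot m)(y\cdot m)}{|y|^2}\,dy.$$
In complex notation, $\xi\cdot y=(\xi\bar y+\bar\xi y)/2$ and $(y^\perp\cdot m)(y\cdot m)=(\bar y^2m^2-y^2\bar m^2)/4i$. Only the term in $\bar y^3$ survives the integration, so the integral equals $(\xi m^2/8i)\int\eta_0(|y|)|y|\,dy$. The limit is thus a nonzero multiple of $\zeta\psi$. Replacing $\eta$ by $\bar\eta$ gives $\bar\zeta\psi$.

The symbols $\zeta\psi$ and $\bar\zeta\psi$ are again regular, so we may iterate. Polynomial approximation in $C^2$ and Lemma 4.6(ii) then give $\Phi(\zeta)\psi\in\mathcal V$ for every smooth $\Phi:\mathbb C\to\mathbb C$.

*Step 2: separating aliases.* Call $b$ *generic* if $\xi\cdot b\ne0$ and $b$ is not parallel to any nonzero element of $\mathbb K$. Almost every point is generic. For such $b$ we have $\zeta(b)\ne0$. Moreover, $\zeta(b+n)\ne\zeta(b)$ for $n\in\mathbb K\setminus\{0\}$, since equality would make $b+n$ a real multiple of $b$.

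As $\zeta$ is continuous and tends to zero at infinity, there is a small disc $O\ni b$ such that $\zeta(O)$ is at positive distance from $\bigcup_{n\ne0}\zeta(O+n)$. Choose a smooth $\Phi$ equal to one on the first set and to zero on the second. We shrink $O$ so that its closure avoids $\mathbb K$ and the line $\xi\cdot k=0$.

Given $\phi\in C_c^\infty(O)$, let $\psi$ be $\xi\cdot k$ times the periodization of $\phi/(\xi\cdot k)$. This is a regular element of $\mathcal V$, and $\Phi(\zeta)\psi=\phi$. Hence $C_c^\infty(O)\subseteq\mathcal V$.

*Step 3: the remaining frequencies.* Given $m\ne0$, choose generic, nonparallel $a,b$ with $a+b=m$ and $|a|,|b|<|m|$. Both terms in the square bracket defining $c(a,b)$ are positive, so $c(a,b)\ne0$. The bracket of two narrow nonnegative bump functions at $a$ and $b$ is then a smooth element of $\mathcal V$ that is supported near $m$ and nonzero at $m$. Multiplying it by periodic functions gives every smooth function supported in a small neighborhood of $m$. A partition of unity completes the proof. ∎

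### 4.4. The entropy condition

To verify Assumption 3.1 we adjoin fictitious observations that determine the flow locally. The mechanism is that of determining modes and nudging [2, 7]. The actual sensors play no part in the determination.

We use two classical consequences of Girsanov's theorem [8, 14]. Let $d\xi=a\,dt+dW$, where $a$ is adapted and square integrable, and let $\mathcal G$ be contained in the initial $\sigma$-field. Then
$$\mathsf H(\xi_{0,T}|\mathcal G)\le\frac12\,\mathbf E\int_0^T|a_t|^2\,dt,\qquad \mathsf H(\xi_{0,T})\ge\frac12\,\mathbf E\int_0^T\big|\mathbf E[a_t|\xi_{0,t}]\big|^2\,dt. \tag{4.4}$$
These bounds extend to cylindrical processes by finite-dimensional projection and martingale convergence.

**Proposition 4.8.** *Assumption 3.1 holds.*

*Proof.* *Step 1: auxiliary observations.* Fix a large $\kappa$ and define
$$\mathsf m(k)=\kappa^2\chi(k/\kappa)\frac{|k|^2}{1+|k|^2},\qquad \varsigma(k)=\gamma+\nu|k|^2+\mathsf m(k).$$
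Let
$$a=-\Big(\frac{\mathsf m}{|k|^2q}\Big)(D)\,\omega=J*u.$$
Here $J$ is a Schwartz kernel, and $\|J\|_{L^1}\le Ce^{C\kappa}$ by Assumption 4.1. Define $O$ by $dO=a\,dt+dW$ for $t\ge0$. Since $\nabla^\perp q(D)a=\mathsf m(D)u$, equation (4.1) becomes
$$u_t=e^{-t\varsigma(D)}u_0-\int_0^tK_{t-t'}*(u_{t'}\otimes u_{t'})\,dt'+\int_0^te^{-(t-t')\varsigma(D)}\nabla^\perp q(D)\,dO_{t'}, \tag{4.5}$$
where $K_t$ is the kernel of $e^{-t\varsigma(D)}\mathbb P\nabla\cdot$.

Uniformly in $\kappa$, we have
$$\varsigma(k)\asymp1+|k|^2+\kappa^2\min(|k|^2,1),\qquad |k|^{|\alpha|}|\partial^\alpha\varsigma(k)|\le C\varsigma(k)\quad(|\alpha|\le2).$$
Let $\varsigma_j$ be the value of $\varsigma$ at $|k|=2^j$. After rescaling, the dyadic piece of $K_t$ at this frequency has $L^1$ norm at most $C2^je^{-ct\varsigma_j}$. Hence
$$\int_0^\infty\|K_t\|_{L^1}\,dt\le C\sum_{j\in\mathbb Z}\frac{2^j}{1+4^j+\kappa^2\min(4^j,1)}\le\frac{C_1}{\kappa}. \tag{4.6}$$

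*Step 2: local determination.* Let $d_{r,t}(\xi)$ be the $L^2$ distance from $\xi$ to the random variables measurable with respect to $O$ restricted to $[0,t]\times[-r,r]^2$. This seminorm decreases in $r$ and $t$. Define
$$\epsilon(t)=\lim_{r\to\infty}\limsup_{N\to\infty}d_{r,t}(u_t(x)).$$
It is bounded by Lemma 4.4, and does not depend on $x$ by homogeneity.

We estimate the three terms of (4.5).

- For $t\ge1$, the kernel of $e^{-t\varsigma(D)}$ has $L^1$ norm at most $C_\kappa t^2e^{-\gamma t}$.
- The last term integrates $O$ against a deterministic kernel that is Schwartz uniformly on bounded time intervals. The part over $[-r,r]^2$ is measurable, and the rest tends to zero in $\|\cdot\|_2^*$ as $r\to\infty$.
- For the nonlinear term, replace $u$ by its projection on the disc of radius $b$. The truncated tensor square is a $2b$-Lipschitz function of $u$. The error is at most $|u|^2\mathbf 1_{|u|>b}$, whose $L^2$ norm is at most $Ce^{-cb^{3/2}}$ by Lemma 4.4.

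Minkowski's inequality and the reverse Fatou lemma now give, for $t\ge1$,
$$\epsilon(t)\le C_\kappa t^2e^{-\gamma t}+\int_0^t\|K_{t-t'}\|_{L^1}\big\{2b\,\epsilon(t')+Ce^{-cb^{3/2}}\big\}\,dt'.$$
Take $b=\kappa/4C_1$. By (4.6),
$$\limsup_{t\to\infty}\epsilon(t)\le Ce^{-c\kappa^{3/2}}. \tag{4.7}$$

*Step 3: entropy.* Partition $\mathbb T$ into $\lfloor N/R\rfloor^2$ squares of side $R\ell$, each with $R^2$ sensors, and a remainder of area $O(RN)$. Let $\xi^i$ and $Y^i$ be the restrictions of $\xi=(O,Y)$ and $Y$ to the $i$th piece, on the time interval $[0,T]$. Let $\bar a^i$ be the drift of $\xi^i$.

The quantity $\mathsf H(\xi|u_0)-\sum_i\mathsf H(\xi^i)$ is the expected relative entropy of the law of $\xi$ given $u_0$ with respect to the product of the laws of the $\xi^i$. It can only decrease when we discard $O$. With (4.4), this yields
$$\mathsf H(Y_{0,T}|u_0)-\sum_i\mathsf H(Y^i)\le\frac12\sum_i\int_0^T\mathbf E\big|\bar a^i_t-\mathbf E[\bar a^i_t|\xi^i_{0,t}]\big|^2\,dt.$$
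Divide by $N^2$ and let $N\to\infty$. The remainder piece contributes nothing to either side. Then let $R\to\infty$, so that all but a vanishing fraction of each square is far from its boundary. The drifts are $J*u$ and $Hu(\ell z)$, so dominated convergence gives
$$\limsup_{R\to\infty}e(R,T)\le\frac12\big(\ell^2\|J\|_{L^1}^2+|H|^2\big)\int_0^T\epsilon(t)^2\,dt.$$
By (4.7),
$$\limsup_{T\to\infty}\limsup_{R\to\infty}e(R,T)/T\le Ce^{C\kappa-c\kappa^{3/2}}.$$
The left side does not depend on $\kappa$, so it is zero. ∎

### 4.5. Proofs of the main results

*Proof of Theorem 4.2.* Theorem 3.2 applies by Lemma 4.5 and Proposition 4.8. Let $g_1,\ldots,g_n$ be real linear functionals with symbols in $C_c^\infty(\mathbb R^2\setminus\{0\})$. They belong to the algebra $\mathscr V$ by Proposition 4.7, so the filter is local at every polynomial in them.

Each $g_j$ integrates $\omega$ against a Schwartz function, so $\|g_j\|_p\le C\sqrt p$ by Lemma 4.4. The Taylor series of $\exp(i\sum_jt_jg_j)$ therefore converges in $L^2$, uniformly in $N$. Approximating by trigonometric polynomials, we find that the filter is local at $\Phi(g_1,\ldots,g_n)$ for every bounded continuous $\Phi$.

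Next, the components of $\{\chi(\lambda D)-\chi(D/\lambda)\}u(x)$ are functionals of this kind. By Lemma 4.4 and Plancherel's theorem, they differ from those of $u(x)$ by $O(\lambda)$ in $L^2$. Hence the filter is local at every bounded Lipschitz function of finitely many point values of $u$.

Finally, the laws of $u_0$ on $C(\mathbb R^2;\mathbb R^2)$ are tight by Lemma 4.4. On a compact set, any bounded continuous $f$ is a uniform limit of such Lipschitz functions, which may be chosen bounded by $\sup|f|$. Thus $f$ is their limit in $\|\cdot\|_2^*$, and the filter is local at $f$. ∎

*Proof of Corollary 4.3.* Tightness follows from Lemma 4.4, (2.1) and Kolmogorov's criterion. Pass to a subsequence converging to $\mathbf P_\infty$. By density in $L^2$, we may assume that $f$ is continuous and $|f|\le1$. For any $\sigma$-field $\mathcal G$,
$$\|\mathbf E[f(u_0)|\mathcal G]\|_2^2=\sup_G\mathbf E[2f(u_0)G-G^2], \tag{4.8}$$
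where $G$ ranges over the $\mathcal G$-measurable variables with $|G|\le1$.

For $\mathcal G=\mathcal F^+_T$ under $\mathbf P_\infty$, it suffices to use continuous functions of finitely many values of $u$ and increments of $Y$. So (4.8) under $\mathbf P_\infty$ is at most its lower limit along the subsequence.

For $\mathcal G=\mathcal F^-_{R,T}$, use Skorokhod's representation to make $u$ converge locally uniformly, almost surely. The translate of Wiener measure by a drift is continuous in total variation with respect to the $L^2$ norm of the drift. Hence the law of the finitely many observation paths converges in total variation, and so does this law weighted by $f(u_0)$. Therefore (4.8) converges for this $\sigma$-field.

By Pythagoras' theorem, the $L^2(\mathbf P_\infty)$ norm of the difference of the two conditional expectations is at most the norm in (3.1). It tends to zero by Theorem 4.2. The last assertion follows by stationarity, because both $\mathcal F^Y_{-T,0}$ and $\sigma\{u_{-T}\}\vee\mathcal F^Y_{-T,0}$ lie between $\mathcal F^-_{R,T}$ and $\mathcal F^+_T$. ∎
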